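\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}{Corollary}[thmx]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Id}{Id}

\title{Stably Bernoulli non-Anosov geodesic flows\\ via conformal deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

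\begin{document}
\maketitle

\begin{abstract}
We construct stably ergodic geodesic flows that are not Anosov. On every closed locally symmetric $n$-manifold of nonconstant negative curvature we find a conformal metric with a $C^{3n+2}$-neighborhood in which every metric has conjugate points and a partially hyperbolic geodesic flow that is Bernoulli, with nonzero Lyapunov exponents, for the Liouville measure. The Anosov property is broken by a conformal factor supported in an arbitrarily small ball. The proof of ergodicity uses neither accessibility nor center bunching. We also obtain a conformal metric without conjugate points whose geodesic flow is partially hyperbolic, stably Bernoulli and not Anosov.
\end{abstract}

\tableofcontents

\section{Introduction}

The geodesic flow of a closed manifold of negative curvature is Anosov, and therefore ergodic for the \textit{Liouville measure} \cite{An}. Since the Anosov property is open, such a flow is \textit{stably ergodic}: it remains ergodic after any small change of the metric. Ergodicity is also known for many metrics with conjugate points, which are never Anosov \cite{Kl}. There are examples on the two-sphere \cite{Do,BG}, on every closed three-manifold \cite{KB}, and on products of spheres \cite{BGR}. These constructions depend on special geometric features and do not produce open sets of metrics. This leads to the question of whether a geodesic flow can be stably ergodic without being Anosov.

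The natural candidates are the partially hyperbolic geodesic flows. The first non-Anosov ones were found by Carneiro and Pujals \cite{CP}, who deformed a locally symmetric metric of nonconstant negative curvature around a closed geodesic. Some of their metrics have conjugate points. De Jesus, Pi\~neyr\'ua and Roma\~na \cite[Theorem A]{JPR1} showed that, on complex and quaternionic hyperbolic manifolds, a partially hyperbolic non-Anosov metric can be found in the conformal class of the symmetric one. They did not decide whether this conformal metric is ergodic or has conjugate points. With a second, non-conformal deformation they obtained an ergodic example of nonpositive curvature, on the boundary of the set of Anosov metrics. In \cite{JPR2} they proved that this example is $C^2$-robustly transitive, which gave the first open set of metrics with conjugate points and topologically transitive geodesic flow. That argument is topological and gives no information on the Liouville measure.

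We replace the deformation around a closed geodesic by a deformation around a point, which acts on geodesics as a thin converging lens. This gives a stronger form of \cite[Theorem A]{JPR1}.

\begin{thmx}\label{A}
Let $(M,g)$ be a closed connected locally symmetric manifold of nonconstant negative curvature, and let $O\subset M$ be a nonempty open set. There is a smooth function $u$, supported in $O$ and arbitrarily $C^0$-small, such that $e^{2u}g$ has conjugate points and its geodesic flow is partially hyperbolic and not Anosov.
\end{thmx}

Our main result is that, after a preliminary $C^\infty$-small conformal change of $g$, this deformation takes place inside an open set of Bernoulli metrics. All metrics in this paper are $C^\infty$.

\begin{thmx}\label{B}
Let $(M,g)$ be as in Theorem \ref{A} and let $n=\dim M$. There are a continuous path $(u_s)_{0\le s\le1}$ in $C^\infty(M)$ with $u_0=0$, and a $C^{3n+2}$-open set $\mc U$ of Riemannian metrics containing every $e^{2u_s}g$, with the following properties.
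\begin{enumerate}
\item The geodesic flow of every metric in $\mc U$ is partially hyperbolic.
\item For every metric in $\mc U$, the Liouville measure is ergodic and Bernoulli, and its Lyapunov exponents transverse to the flow are nonzero.
\item The metric $e^{2u_1}g$ has conjugate points.
\end{enumerate}
\end{thmx}

The set $\mc U$ is open among all metrics, conformal to $g$ or not. From the end of the path we obtain what are, to our knowledge, the first stably ergodic geodesic flows that are not Anosov.

\begin{corox}\label{B1}
There is a nonempty $C^{3n+2}$-open set of metrics on $M$ with conjugate points whose geodesic flows are partially hyperbolic, non-Anosov and Bernoulli. It contains real-analytic metrics conformal to $g$.
\end{corox}

From the parameter at which the path first leaves the Anosov metrics we obtain the following.

\begin{corox}\label{B2}
There is a metric conformal to $g$, without conjugate points, whose geodesic flow is partially hyperbolic, non-Anosov and $C^{3n+2}$-stably Bernoulli.
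\end{corox}

Compared with \cite{JPR2}, Corollary \ref{B1} replaces transitivity by the Bernoulli property, but in a finer topology. We do not claim stability in the $C^2$ topology. Bochi's theorem on $C^1$-generic symplectic diffeomorphisms \cite{Bo} suggests that the exponents need not stay nonzero there. We also make no claim about expansivity or measures of maximal entropy.

The criterion of Burns and Wilkinson \cite{BW} requires center bunching, which already fails for $g$, because the strong exponent is exactly twice the weak one. We control the Lyapunov exponents directly instead. The lens can turn an expanding Lagrangian subspace into a contracting one, and we must show that this rarely has a lasting effect. To do so we first make the stable bundle so irregular along strong unstable curves that no smooth Lagrangian field can follow it. We then prove that the iterates of a smooth Lagrangian field remain uniformly smooth on most of the curve, however small the lens is.

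Several of the ideas come from earlier work. The general scheme is related to expansion on average \cite{DK}, which Cooper \cite{Co} recently used to obtain stable ergodicity for diffeomorphisms with two-dimensional center; our center has dimension at least four. Studying an invariant bundle along unstable leaves modulo polynomials is an idea of Tsujii--Zhang \cite{TZ} and Eskin--Potrie--Zhang \cite{EPZ}. Our control of curves combines an elementary version of Yomdin's method \cite{Yo}, applied to Lyapunov exponents by Burguet \cite{Bu}, with the growth lemma for billiards \cite{CM}. We treat the lens as a singularity in the manner of Katok and Strelcyn \cite{KS}, and conclude by a Hopf argument with Pesin manifolds as in \cite{BDP,RRTU}.

Section \ref{s:prel} collects the background. In Section \ref{s:lens} we construct the lens and show that it creates conjugate points. In Section \ref{s:ph} we prove partial hyperbolicity, with constants independent of the size of the lens, and deduce Theorem \ref{A}. Section \ref{s:rough} contains the preliminary conformal change, and Section \ref{s:growth} the growth lemma. Theorem \ref{B} and its corollaries are proved in Section \ref{s:proofB}.

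\section{Preliminaries}\label{s:prel}

From now on $(M,g)$ is as in Theorem \ref{A}, and $r:=3n$. The letter $C$ denotes positive constants that may change from line to line.

\subsection{Riemannian geometry}

The universal cover of $M$ is a complex, quaternionic or Cayley hyperbolic space, and its isometry group is transitive on unit vectors. We normalize the curvature to $-1\le K\le-\frac14$. For a unit vector $v$ there is an orthogonal splitting $v^\perp=A(v)\oplus B(v)$, parallel along the geodesic of $v$, with
\[
R(w,v)v=-w_A-\tfrac14w_B .
\]
We write $d=\dim A\in\{1,3,7\}$ and $b=\dim B=n-1-d\ge2$. The injectivity radius of $g$ is denoted by $\ell_0$.

\begin{lemma}\label{twice}
For almost every $p_0\in M$, no geodesic of $g$ passes through $p_0$ at three different times.
\end{lemma}

\begin{proof}
Let $1,\gamma_1,\gamma_2$ be distinct deck transformations. The points $q$ of the universal cover for which $q,\gamma_1q,\gamma_2q$ lie on one geodesic form the real-analytic set
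\[
\{q:\exp_q^{-1}(\gamma_1q)\wedge\exp_q^{-1}(\gamma_2q)=0\}.
\]
Let $q$ tend to a point at infinity fixed by none of $\gamma_1,\gamma_2,\gamma_1^{-1}\gamma_2$. The three points then tend to three distinct points at infinity, so they are eventually not on one geodesic. The analytic set is therefore proper, hence null. There are countably many such sets.
\end{proof}

\subsection{Geodesic flow}

We identify the unit tangent bundles of all metrics with the manifold $X$ of rays in $T^*M$, with projection $\pi:X\to M$. All geodesic flows then preserve the same contact structure $\mc S\subset TX$, and are conjugated to their inverses by the same flip $v\mapsto-v$. Each flow preserves a symplectic form $\omega$ on $\mc S$, the differential of its contact form. These forms are positive multiples of one another, so the bundle $\wh X\to X$ of Lagrangian subspaces of $\mc S$ does not depend on the metric. A geodesic flow $\psi^t$ induces a flow $\wh\psi^t$ on $\wh X$. We write vectors of $\mc S$ as initial conditions $(J,J')$ of orthogonal Jacobi fields, so that $d\pi(J,J')=J$.

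For an Anosov geodesic flow with generator $G$, we write $\mc S=E^s\oplus E^u$ for the full stable and unstable bundles, which are Lagrangian, and put $E^{0u}=E^u\oplus\R G$. A metric with Anosov geodesic flow has no conjugate points \cite{Kl}. Having conjugate points is a $C^2$-open condition, since it means that the index form of some geodesic segment takes a negative value.

For the metric $g$, the bundle $\mc S$ is the sum of the four smooth invariant bundles
\[
\{(w,\pm w):w\in A\},\qquad\{(w,\pm\tfrac12w):w\in B\},
\]
on which the flow multiplies norms by $e^{\pm t}$ and $e^{\pm t/2}$. We put $E_0^{uu}=\{(w,w):w\in A\}$ and denote the full stable bundle of $g$ by $E^s_0$.

\subsection{Partial hyperbolicity}

A geodesic flow $\psi^t$ is \textit{partially hyperbolic} if there are an invariant splitting $\mc S=E^{ss}\oplus E^c\oplus E^{uu}$ into nontrivial bundles and numbers $\lambda_1>\lambda_2\ge0$ such that, for $t\ge0$,
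\[
\norm{D\psi^t|E^{ss}}\le Ce^{-\lambda_1t},\qquad
\norm{D\psi^{-t}|E^{uu}}\le Ce^{-\lambda_1t},\qquad
\norm{D\psi^{\pm t}|E^{c}}\le Ce^{\lambda_2t}.
\]
This condition is $C^2$-open in the metric, and the splitting varies continuously. The bundle $E^{uu}$ integrates uniquely to a foliation $W^{uu}$ with smooth leaves. Local leaves depend continuously, in the $C^\infty$ topology, on the point and the metric. The same holds for the unstable foliation of an Anosov flow \cite{HPS}.

The foliation $W^{uu}$ is absolutely continuous, and invariant measurable sets are saturated by it up to null sets \cite{BrP}. By Fubini's theorem inside a leaf, this has the following consequence.

\begin{lemma}\label{curve}
Let $Y\subset X$ be an invariant set of positive volume. For almost every $x\in Y$, every neighborhood of $x$ in $W^{uu}(x)$ contains a smooth regular curve almost all of whose points lie in $Y$.
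\end{lemma}

We also use non-stationary linearization.

\begin{theorem}[\cite{GK,Ka}]\label{linear}
Suppose that $\norm{D\psi^t|E^{uu}}\le Ce^{t+\ve|t|}$ for all $t\in\R$, with $\ve<\frac13$. There is a unique family of smooth diffeomorphisms $\mc E_x:E^{uu}(x)\to W^{uu}(x)$, continuous in $x$ for the $C^\infty$ topology on compact sets, such that
\[
\mc E_x(0)=x,\qquad D\mc E_x(0)=\Id,\qquad\psi^t\circ\mc E_x=\mc E_{\psi^tx}\circ D\psi^t .
\]
\end{theorem}

This theorem holds for extensions over any compact base. Hence $\mc E_x$ is also continuous in the parameter of a smooth family of such flows.

\begin{definition}
A \textit{pair} for a partially hyperbolic geodesic flow is a curve $s\mapsto(c(s),L(s))$ in $\wh X$, defined on a compact interval, such that $0\ne c'(s)\in E^{uu}(c(s))\subset L(s)$ for all $s$.
\end{definition}

The flow $\wh\psi^t$ sends pairs to pairs. Since $E^{uu}$ is isotropic and smooth along its leaves, every smooth regular curve in a leaf is the projection of a smooth pair.

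\subsection{Nonuniform hyperbolicity}

We call a geodesic flow \textit{nonuniformly hyperbolic} if its Lyapunov exponents on $\mc S$ are nonzero at Liouville-almost every point. Since the exponents come in opposite pairs, this means that $n-1$ of them are positive. We then write $\mc S=E^-\oplus E^+$ for the splitting by the sign of the exponents. Both spaces are Lagrangian. The \textit{basin} of an invariant measure is the set of points whose forward orbits equidistribute to it.

\begin{theorem}[\cite{Pe,PS,BP,KB}]\label{pesin}
For a nonuniformly hyperbolic geodesic flow the following hold.
\begin{enumerate}
\item Up to a null set, $X$ is a countable union of ergodic components of positive volume. We identify each component with its normalized volume $\mu$.
\item Almost every point $x$ has smooth stable and unstable manifolds $W^-(x)$ and $W^+(x)$, formed by the points exponentially asymptotic to $x$ in the future and in the past. They are tangent to $E^-$ and $E^+$ at their Oseledets regular points.
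\item These laminations are absolutely continuous. In particular, for $\mu$-almost every $x$, almost every point of $W^+(x)$ is in the basin of $\mu$. Moreover, if an $n$-dimensional submanifold meets $W^-(y)$ transversally for all $y$ in a set of positive $\mu$-measure, then it meets the basin of $\mu$ in a set of positive $n$-dimensional volume.
\item \emph{(Katok--Burns, for contact flows.)} The flow is Bernoulli on each ergodic component.
\end{enumerate}
\end{theorem}

\section{Breaking the Anosov property in a small ball}\label{s:lens}

We look for a conformal factor that replaces $J'$ by approximately $J'-\kappa'J$ whenever a geodesic crosses its support. It is important that $\kappa'$ be a scalar, because then the splitting $A\oplus B$ is respected. The largest value $\kappa$ of $\kappa'$ must be large enough to focus the directions in $B$, and too small to destroy the expansion in $A$. We fix
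\begin{equation}\label{kappa}
1<\kappa<\frac2{1+e^{-\ell_0}} .
\end{equation}

\begin{lemma}\label{profile}
For every $\eta>0$ there is a smooth radial function $H$ on $\R^n$, supported in the closed unit ball, with the following property. For a unit vector $v$ and $y\perp v$, the form
\[
\Theta(y,v)=-\int_\R\Hess H(y+\tau v)|_{v^\perp}\,d\tau
\]
is within $\eta$ of $\kappa'\Id$ for some $\kappa'\in[0,\kappa]$, and $\Theta(0,v)=\kappa\Id$.
\end{lemma}

\begin{proof}
Since $\int_0^1dw/w=\infty$, there is a smooth $\chi:[0,\infty)\to[0,\kappa]$, equal to $\kappa$ near $0$ and to $0$ on $[1,\infty)$, with $|w\chi'(w)|\le\eta/2$. Put
$H(y)=\frac1{2\pi}\int_\R\chi(|y|^2+\sigma^2)\,d\sigma$.
Polar coordinates in $(\tau,\sigma)$ give, for $y\perp v$,
\[
\int_\R H(y+\tau v)\,d\tau=\frac12\int_{|y|^2}^\infty\chi(w)\,dw .
\]
Differentiating twice, we get $\Theta(y,v)=\chi(|y|^2)\Id+2\chi'(|y|^2)\,y\otimes y$.
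\end{proof}

Let $\bar g$ be a metric $C^2$-close to $g$, with geodesic flow $\varphi^t$, and let $p\in M$. In $\bar g$-normal coordinates $q$ at $p$, define the \textit{lens metrics}
\[
g_{\rho,\beta}=e^{2u}\bar g,\qquad u(q)=\beta\rho H(q/\rho),\qquad0\le\beta\le1,
\]
for small $\rho>0$. A \textit{passage} of an orbit is a maximal time interval that it spends over the closed ball of radius $\rho$ about $p$. We also introduce the open sets
\[
\Sigma_N(a)=\{x\in X:\pi\varphi^tx\in B(p,a)\text{ for some }t\in[0,N]\}.
\]

\begin{lemma}\label{passage}
Let $\psi^t$ be the geodesic flow of $g_{\rho,\beta}$. The following hold for small $\rho$, with constants independent of $\rho$ and $\beta$.
\begin{enumerate}
\item A passage lasts at most $3\rho$. Over any part of it, the derivative of the flow and its inverse are bounded, and the component $J$ of a unit vector changes by $O(\rho)$. Over the whole passage the derivative is
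\[
(J,J')\mapsto(J,J'-\beta\Theta J)+O(\rho),
\]
where $\Theta$ is one of the forms in Lemma \ref{profile}.
\item For $0\le t\le N$ we have $\dist(\psi^t,\varphi^t)\le C_N\rho$ and $\norm{D^j\psi^t}\le C_N\rho^{1-j}$ for $1\le j\le r+1$. Moreover $\psi^t=\varphi^t$ near every point outside $\Sigma_N(2\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flow is induced by the Hamiltonian $e^{-u(q)}|\zeta|_{\bar g}$ on $T^*M\setminus0$. With $q=\rho y$ and $t=\rho\tau$, Hamilton's equations become
\[
\frac{dy}{d\tau}=\frac\zeta{|\zeta|}+\rho\,a_1(\rho,\beta,y,\zeta),\qquad
\frac{d\zeta}{d\tau}=\rho\beta|\zeta|\nabla H(y)+\rho^2a_2(\rho,\beta,y,\zeta),
\]
where $a_1,a_2$ are smooth up to $\rho=0$. The rescaled orbit is thus within $O(\rho)$ of a unit speed line, which bounds the duration of a passage. For bounded $\tau$ and $y$, the time $\rho\tau$ map has the form
\[
(q,\zeta)\mapsto\Big(q+\rho\tau\frac{\zeta}{|\zeta|}+\rho^2b_1,\ \zeta+\rho\beta|\zeta|\int_0^\tau\nabla H\Big(\frac q\rho+\sigma\frac{\zeta}{|\zeta|}\Big)d\sigma+\rho^2b_2\Big),
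\]
with $b_1,b_2$ smooth functions of $(\rho,\beta,\tau,q/\rho,\zeta)$. Differentiating once gives (1). This map moves points by $O(\rho)$, and its derivatives of order $j$ are $O(\rho^{1-j})$. Different passages are at least $\ell_0$ apart, and between them the flow is $\varphi^t$. Composing gives (2).
\end{proof}

\begin{lemma}\label{conjugate}
If $\bar g$ is $C^2$-close enough to $g$, then $g_{\rho,1}$ has conjugate points for all small $\rho$.
\end{lemma}

\begin{proof}
For $f(t)=e^{-|t|/2}$ we have $\int(f'^2+\frac14f^2)\,dt-\kappa f(0)^2=1-\kappa<0$. Fix a smooth $f$, supported in some $[-R,R]$, for which this quantity is still negative. Take a $\bar g$-geodesic $\gamma:[-R,R]\to M$ that passes through $p$ only at time $0$. Since $\bar g$ is close to $g$, there is a parallel unit normal field $w$ along $\gamma$ with $K_{\bar g}(w,\gamma')$ close to $-\frac14$.

Because $u$ is radial, $\gamma$ is a reparametrized geodesic of $g_{\rho,1}$, and $e^{-u}w$ is parallel along it. The new sectional curvature $\widetilde K$ satisfies
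\[
e^{2u}\widetilde K(w,\gamma')=K_{\bar g}(w,\gamma')-\Hess u(w,w)-\Hess u(\gamma',\gamma')+O(|du|^2).
\]
Here $u=O(\rho)$ and $du=O(1)$, and both vanish for $|t|>\rho$. We have $\Theta(0,v)=\kappa\Id$ and $\int\Hess H(\tau v)(v,v)\,d\tau=0$. So, as $\rho\to0$, the index form of the field $fe^{-u}w$ tends to
\[
\int\big(f'^2-K_{\bar g}(w,\gamma')f^2\big)dt-\kappa f(0)^2<0.\qedhere
\]
\end{proof}

\section{The deformed flow is partially hyperbolic}\label{s:ph}

\subsection{Cone invariance in the limit}

We first study the linear maps that appear as $\rho\to0$. A \textit{model of length $t$} is a map $\Lambda:(J(0),J'(0))\mapsto(J(t),J'(t))$ obtained by solving the Jacobi equation of $g$ along a geodesic with at most two \textit{kicks}. A kick at time $t_i$ replaces $J'$ by $J'-\kappa_iJ$, where $\kappa_i\in[0,\kappa]$. Two kicks are required to be at least $\ell_0$ apart. We use the cones
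\[
\mc C(\alpha)=\{\xi\in\mc S:\dist(\xi,E^{uu}_0)\le\alpha|\xi|\}.
\]

\begin{lemma}\label{model}
There are $c_0,C_0>0$ and $\alpha\in(0,1)$ such that every model of length $t$ satisfies:
\begin{enumerate}
\item $\norm\Lambda\le C_0e^t$.
\item $|d\pi\Lambda\xi|\ge c_0e^t|\xi|$ for $\xi\in\mc C(\alpha)$.
\item If there is no kick in the last $T$ units of time, then $\dist(\Lambda\xi,E_0^{uu})\le C_0e^{t-T/2}|\xi|$ for all $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is clear. For (3), apply (1) up to time $t-T$, and note that afterwards the components outside $E_0^{uu}$ grow at most by $e^{T/2}$.

For (2), take first $\xi=(w,w)$ with $w\in A$. In a parallel frame $J(t)=j(t)w$, where
\[
j(t)=e^t-\sum_{t_i\le t}\kappa_i\,j(t_i)\sinh(t-t_i).
\]
Since $\kappa<2$, the numbers $j(t_i)$ are positive, so $e^{-t}j(t)$ is nonincreasing. Its limit as $t\to\infty$ is
\[
\Big(1-\frac{\kappa_1}2\Big)\Big(1-\frac{\kappa_2}2\Big)-\frac{\kappa_1\kappa_2}4e^{-2(t_2-t_1)}\ \ge\ \Big(1-\frac\kappa2\Big)^2-\frac{\kappa^2}4e^{-2\ell_0},
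\]
where a missing kick counts as $\kappa_i=0$. The right side is positive by \eqref{kappa}. This proves (2) on $E_0^{uu}$, and (1) extends it to a narrow cone.
\end{proof}

\subsection{Cone invariance for the lens metrics}

Fix a point $p_0$ as in Lemma \ref{twice}.

\begin{proposition}\label{PH}
There are $\eta>0$, a $C^2$-neighborhood $\mc V$ of $g$ and a neighborhood $V$ of $p_0$ such that the following holds for $\bar g\in\mc V$, $p\in V$, all small $\rho$ and all $\beta\in[0,1]$. The geodesic flow $\psi^t$ of every metric in some $C^2$-neighborhood of $g_{\rho,\beta}$ is partially hyperbolic with $\dim E^{uu}=d$, and for $t\ge0$
\begin{gather}
\norm{D\psi^{\pm t}}\le Ce^{1.05t},\quad
\norm{D\psi^{-t}|E^{uu}}\le Ce^{-0.95t},\quad
\norm{D\psi^t|E^{ss}\oplus E^c}\le Ce^{0.9t},\label{rates}\\
|\xi|\le C|d\pi\,\xi|\quad\text{for }\xi\in E^{uu}.\label{horizontal}
\end{gather}
The constant $C$ does not depend on $\rho$ or $\beta$.
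\end{proposition}

\begin{proof}
Choose $T$ so large that $8C_0e^{-T/2}\le\alpha c_0$ and, for all $t\in[T,4T]$,
\[
2C_0e^t\le e^{1.04t},\qquad\tfrac12c_0e^t\ge e^{0.96t},\qquad4\alpha^{-1}C_0e^{t-T/2}\le e^{0.89t}.
\]
The last condition can be met because $t-T/2\le7t/8$.

Consider first the flow of $g_{\rho,\beta}$ itself. If $\mc V$, $V$ and $\rho$ are small, no orbit segment of length $4T$ meets three passages. Otherwise a limit of such segments would contradict Lemma \ref{twice}. By Lemma \ref{passage}, the derivative along a segment of length at most $4T$ that contains only whole passages is then as close as we wish to a model, provided $\mc V$, $\eta$ and then $\rho$ are small. So it satisfies Lemma \ref{model} with the constants $c_0/2$ and $2C_0$.

Call a time $\tau$ on an orbit \textit{free} if $[\tau-T,\tau]$ meets no passage. For any $a$, one of the times $a$, $a+\frac32T$, $a+3T$ is free. Hence every orbit has a bi-infinite sequence of free times with gaps in $[T,4T]$. Over a gap of length $t$, our choice of $T$ shows that the derivative
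\begin{itemize}
\item has norm at most $e^{1.04t}$ on $\mc S$;
\item maps $\mc C(\alpha)$ into $\mc C(\alpha/2)$, stretching its vectors by at least $e^{0.96t}$;
\item stretches by at most $e^{0.89t}$ any vector whose image is outside $\mc C(\alpha/2)$.
\end{itemize}
The cone criterion gives an invariant splitting $\mc S=E^{cs}\oplus E^{uu}$ along the orbit, with $\dim E^{uu}=d$. At the chosen times $E^{uu}$ lies in $\mc C(\alpha/2)$, and $E^{cs}$ meets this cone only at $0$. Derivatives over times at most $4T$ are uniformly bounded. We therefore obtain the estimates \eqref{rates} with exponents $1.04$, $0.96$, $0.89$ and with $E^{cs}$ in place of $E^{ss}\oplus E^c$.

These estimates characterize the two subspaces and imply their continuity. The flip gives a second splitting $E^{ss}\oplus E^{cu}$ and the estimates for negative times. By the rates, $E^{ss}\subset E^{cs}$ and $E^{uu}\subset E^{cu}$. So $E^c=E^{cs}\cap E^{cu}$ completes a partially hyperbolic splitting, with $\dim E^c=2b$.

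To get \eqref{horizontal} at a given time, apply Lemma \ref{model}(1),(2) from the previous chosen free time. If a passage is in progress, stop at its beginning and use Lemma \ref{passage}(1).

Finally, the splitting is continuous in the metric. So \eqref{horizontal} persists in a neighborhood of $g_{\rho,\beta}$, with twice the constant. There is a time, independent of $\rho$ and $\beta$, at which the inequalities \eqref{rates} hold strictly with $C=1$. They persist as well, and iterating them gives \eqref{rates} with a uniform constant.
\end{proof}

From now on $\eta$ and $H$ are fixed. We shrink $\mc V$ so that its metrics have negative curvature and satisfy Lemma \ref{conjugate}.

\subsection{Proof of Theorem \ref{A}}

Choose $p_0\in O$, and take $\bar g=g$ and $p=p_0$. For small $\rho$ the metric $g_{\rho,1}$ has partially hyperbolic geodesic flow by Proposition \ref{PH}. It has conjugate points by Lemma \ref{conjugate}, so the flow is not Anosov. The function $u$ is $O(\rho)$ and is supported in $O$. \qed

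\section{Breaking the smoothness of the stable bundle}\label{s:rough}

For the metric $g$ there are smooth pairs along which $L$ meets the stable bundle everywhere. In this section we remove them by a small conformal change. There is no lens in this section.

\begin{proposition}\label{rough}
There is $h\in C^\infty(M)$ such that, for all small $\delta>0$, the geodesic flow of $e^{2\delta h}g$ has the following property. For every pair $(c,L)$ of class $C^n$,
\begin{equation}\label{NT}
L(s)\cap E^s(c(s))=0\quad\text{for almost every }s .
\end{equation}
\end{proposition}

\subsection{The stable bundle along a strong unstable leaf}

Fix $h$ for the moment, and let $\varphi^t$ be the geodesic flow of $e^{2\delta h}g$, with generator $G$. For small $\delta$ it is Anosov and partially hyperbolic, and $E^u$ is transverse to the smooth Lagrangian bundle $E_0^s$. Put
\[
F=E_0^s\cap(E^{uu})^\omega,
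\]
where $(E^{uu})^\omega$ is the symplectic orthogonal. The bundle $F$ has rank $b$. Let $\Phi^t:F\to F$ be $D\varphi^t$ followed by the projection onto $E_0^s$ along $E^u$. It is a well-defined cocycle, because $E^u\subset(E^{uu})^\omega$ are invariant bundles. For $\delta=0$ we have $F=\{(w,-\frac12w):w\in B\}$. So, with $\ve=1/(10n)$ and $\delta$ small,
\begin{equation}\label{pinch}
\norm{D\varphi^t|E^{uu}}\le Ce^{t+\ve|t|},\qquad\norm{\Phi^t}\le Ce^{-t/2+\ve|t|}\qquad(t\in\R).
\end{equation}

Let $\Pi^s$ be the projection onto $E^s$ along $E^u$. We define bilinear forms on $F$ and on $E^s_0$ by
\[
S(\xi,\xi')=\omega(\xi,\Pi^s\xi'),\qquad\mc K(\xi,\xi')=\omega(\xi,[G,\xi']).
\]
In the second formula $\xi'$ is extended to a section of $E_0^s$. Since $E^s_0$, $E^s$ and $E^u$ are Lagrangian, the choice of extension is irrelevant and both forms are symmetric. The form $\mc K$ is smooth in the point and in $\delta$, and vanishes for $\delta=0$.

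The function $t\mapsto\omega(\xi,D\varphi^{-t}\Phi^t\xi')$ vanishes at $0$ and tends to $S(\xi,\xi')$ as $t\to\infty$. The vector $D\varphi^{-t}\Phi^t\xi'$ moves parallel to $E^u$, so $[G,\Phi^t\xi']\in E^u$. The derivative of the function is therefore
$\omega(D\varphi^t\xi,[G,\Phi^t\xi'])=\mc K(\Phi^t\xi,\Phi^t\xi')$, and
\begin{equation}\label{Sformula}
S=\int_0^\infty(\Phi^t)^*\mc K\,dt .
\end{equation}

We parametrize leaves by the maps $\mc E_x$ of Theorem \ref{linear}, and trivialize $F$ along them by the usual unstable holonomies
\[
\mc P_x(w)=\lim_{t\to\infty}\Phi^t\circ\iota_t\circ\Phi^{-t}:F(x)\to F(\mc E_xw).
\]
Here $\iota_t$ identifies the fibers at the nearby points $\varphi^{-t}x$ and $\varphi^{-t}\mc E_xw$, by parallel transport and orthogonal projection. The bundle $F$ and the cocycle are uniformly smooth along the leaves. For integer $t$, consecutive terms of the limit differ by a right factor $\Id+\Phi^tR_t(D\varphi^{-t}w)\Phi^{-t}$, where the cocycle is taken along the orbit of $x$ and $R_t$ is uniformly smooth with $R_t(0)=0$. By \eqref{pinch}, this factor is $\Id+O(e^{-(1-3\ve)t})$ in every $C^j$ norm on bounded sets of $w$. So the limit exists, is invertible and smooth in $w$, and is continuous in $(x,\delta)$ together with its derivatives in $w$. It satisfies $\Phi^t\mc P_x(w)=\mc P_{\varphi^tx}(D\varphi^tw)\Phi^t$.

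Let $S_x(w)$ and $\mc K_x(w)$ be the pullbacks of $S$ and $\mc K$ by $\mc P_x(w)$. Put
\[
I_t(w)=(\Phi^t)^*\mc K_{\varphi^tx}(D\varphi^tw)=\mc P_x(w)^*(\Phi^t)^*\mc K,
\]
and let $I^1_t$ be the Taylor polynomial of $I_t$ of order one at $w=0$. These are symmetric forms on $F(x)$. The object we study is
\begin{equation}\label{Zdef}
Z_x(w)=\int_0^\infty I_t(w)\,dt+\int_{-\infty}^0\big(I_t(w)-I_t^1(w)\big)\,dt .
\end{equation}
By \eqref{pinch} and Taylor's formula, both integrands are $O(|\delta|e^{-(1-4\ve)|t|})$ for bounded $w$. The same bound holds for each derivative of the second integrand. Hence $Z_x(w)$ is jointly continuous, and by \eqref{Sformula} the difference $Z_x-S_x$ is smooth in $w$. Shifting the time in \eqref{Zdef} gives, for $t\ge0$,
\begin{equation}\label{selfsimilar}
Z_x(w)=(\Phi^t)^*Z_{\varphi^tx}(D\varphi^tw)+a_t(w),\qquad a_t=\int_0^tI^1_\tau\,d\tau .
\end{equation}
The function $a_t$ is affine. Its constant term is bounded and its linear part is $O(e^{3\ve t})$.

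Consider triples $z=(x,e,\mathbf f)$, where $e\in E^{uu}(x)$ is a unit vector and $\mathbf f$ is an orthonormal basis of $F(x)$. Let $Z_z(\sigma)\in\Sym_b$ be the symmetric $b\times b$ matrix of $Z_x(\sigma e)$ in this basis. Let $\mc Q$ be the space of polynomials $Q(\sigma,Y)$ on $\R\times\Sym_b$ of degree at most $b$ in $\sigma$ and at most $b$ in $Y$. The condition we need is
\begin{equation}\label{star}
\text{for every $z$, no nonzero $Q\in\mc Q$ satisfies $Q(\sigma,Z_z(\sigma))=0$ for all $\sigma\in[0,1]$.}
\end{equation}

\begin{lemma}\label{blowup}
Condition \eqref{star} implies \eqref{NT} for every pair of class $C^n$.
\end{lemma}

\begin{proof}
Suppose that $\mc T=\{s:L(s)\cap E^s\ne0\}$ has a density point, say $s=0$. Write $c(s)=\mc E_x(w(s))$ with $x=c(0)$.

Consider the symplectic space $(E^{uu})^\omega/E^{uu}=F\oplus(E^u/E^{uu})$. The image of $E^s\cap(E^{uu})^\omega$ in it is the graph of $S$. Since $E^{uu}\subset L\subset(E^{uu})^\omega$, we have $s\in\mc T$ exactly when this graph meets the Lagrangian $L/E^{uu}$ nontrivially. This is the vanishing of a $b\times b$ determinant whose entries are affine in $S$. The determinant is not identically zero in $S$, because Lagrangians transverse to a given one are dense. As $Z_x-S_x$ is smooth, we obtain
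\[
P\big(s,Z_x(w(s))\big)=0\qquad(s\in\mc T),
\]
where $P(s,\cdot)$ is a nonzero polynomial of degree at most $b$, with coefficients of class $C^{b+1}$ in $s$.

We now magnify this relation. Put $\lambda_t=|D\varphi^tw'(0)|$. By \eqref{pinch},
\[
w_t(\sigma):=D\varphi^tw(\sigma/\lambda_t)=\sigma e_t+O(e^{-(1-3\ve)t})\qquad(0\le\sigma\le1),
\]
with $|e_t|=1$. Choose orthonormal bases of the spaces $F(\varphi^tx)$ and set
\[
P_t(\sigma,Y)=P\big(\sigma/\lambda_t,\ (\Phi^t)^*Y+a_t(w(\sigma/\lambda_t))\big).
\]
By \eqref{selfsimilar}, $P_t(\sigma,Z_{\varphi^tx}(w_t(\sigma)))=0$ whenever $\sigma/\lambda_t\in\mc T$. Let $Q_t\in\mc Q$ be the Taylor polynomial of $P_t$ of order $b$ in $\sigma$ at $0$. Each derivative in $\sigma$ gains a factor $O(e^{3\ve t}/\lambda_t)$. So, for $\sigma\in[0,1]$ and bounded $Y$,
\[
|P_t-Q_t|\le Ce^{-(b+1)(1-4\ve)t}.
\]
On the other hand, the top homogeneous part of $Q_t(0,\cdot)$ is that of $P(0,\cdot)$ composed with $(\Phi^t)^*$. Hence
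\[
\norm{Q_t}\ge C^{-1}e^{-b(1+2\ve)t}.
\]
Our choice of $\ve$ gives $(b+1)(1-4\ve)>b(1+2\ve)$, so $|P_t-Q_t|=o(\norm{Q_t})$.

Take $t\to\infty$ along a sequence for which $Q_t/\norm{Q_t}$ converges to some $Q\ne0$, and the triples at $\varphi^tx$ converge to some $z$. Since $0$ is a density point, every $\sigma\in[0,1]$ is a limit of points of $\lambda_t\mc T\cap[0,1]$. By continuity $Q(\sigma,Z_z(\sigma))=0$ on $[0,1]$, contradicting \eqref{star}.
\end{proof}

\subsection{The linearized condition}

Let $\dot{\mc K}$ be the derivative of $\mc K$ at $\delta=0$. The corresponding derivative of $G$ at a unit vector $v$ has horizontal part $-hv$ and vertical part $\nabla h-dh(v)v$. Hence
\begin{equation}\label{Kdot}
\dot{\mc K}(\xi,\xi')=\pm\Hess h(d\pi\,\xi,d\pi\,\xi')+\text{terms linear in $h$ and $dh$},
\end{equation}
where the sign depends only on the convention for $\omega$. Define $Z^h$ by \eqref{Zdef}, using the flow of $g$ and the form $\dot{\mc K}$. It is linear in $h$, and both integrands are bounded by $C\norm h_{C^4}e^{-|t|}$. By dominated convergence,
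\begin{equation}\label{Zlimit}
\delta^{-1}Z_{z_\delta}(\sigma)\to Z^h_z(\sigma)\qquad\text{when $\delta\to0$ and the triples $z_\delta$ tend to $z$.}
\end{equation}

For $g$ the triples form a compact smooth manifold $\mc Z$. The maps $\mc E$ and $\mc P$ are canonical, so they commute with the isometries of the universal cover, and are therefore smooth in $x$. Thus the integrands defining $Z^h_z(\sigma)$ have Lipschitz constants in $z$ at most $C_he^{C|t|}$, with $C$ depending only on $g$. Together with the exponential decay, this shows that $Z_z^h(\sigma)$ is H\"older in $z$, with an exponent $\vartheta\in(0,1)$ independent of $h$.

\begin{lemma}\label{onto}
For every $z\in\mc Z$ and $m\ge1$ there are distinct $\sigma_1,\dots,\sigma_m\in[0,1]$ such that $h\mapsto(Z_z^h(\sigma_i))_{i}$ maps $C^\infty(M)$ onto $(\Sym_b)^m$.
\end{lemma}

\begin{proof}
Let $\gamma_\sigma$ be the $g$-geodesic with initial vector $\mc E_x(\sigma e)$. The map $(\sigma,t)\mapsto\gamma_\sigma(t)$ is an immersion. Choose $m$ points $(\sigma_i,t_i)$ independently and uniformly in $[0,1]\times[1,2]$, and put $q_i=\gamma_{\sigma_i}(t_i)$. We claim that almost surely:
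\begin{enumerate}
\item[(a)] $\gamma_{\sigma_j}(t)=q_i$ only for $j=i$ and $t=t_i$.
\item[(b)] There is $C$ such that, for $t\le0$, the points $\gamma_0(t)$ and $\gamma_{\sigma_j}(t)$ are at distance at least $C^{-1}e^{-|t|/4}$ from every $q_i$.
\end{enumerate}
A geodesic has zero two-dimensional measure. This gives (a) for $j\ne i$, and shows that $q_i\notin\gamma_0$. The geodesics $\gamma_\sigma$ are backward asymptotic, so at most one is closed. Each of the others has countably many self-intersection times. This gives (a) for $j=i$.

The probability that $q_i$ is within $a$ of a given unit geodesic segment is $O(a)$. So the Borel--Cantelli lemma gives (b) for $\gamma_0$. For $\gamma_{\sigma_j}$ it then follows from (a) and from $\dist(\gamma_\sigma(t),\gamma_0(t))\le Ce^{-|t|}$ for $t\le0$.

Fix such points and an index $i$. In normal coordinates at $q_i$ put $h_\rho(q)=\rho H_1(q/\rho)$, where $H_1$ is any smooth function supported in the unit ball. We compute $\lim_{\rho\to0}Z_z^{h_\rho}(\sigma_j)$.

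By (b), the second integrand in \eqref{Zdef} vanishes unless $e^{-|t|}\le C\rho^4$. Since $\norm{h_\rho}_{C^4}=O(\rho^{-3})$, the second integral is $O(\rho)$. In the first integral, a visit to $B(q_i,\rho)$ at time $t$ contributes $O(e^{-t})$, and visits are at least $\ell_0$ apart. By (a), the times of all visits tend to infinity as $\rho\to0$, except for the visit of $\gamma_{\sigma_i}$ at time $t_i$.

So the limit is $0$ for $j\ne i$. For $j=i$, by \eqref{Kdot}, it is the matrix of
\[
\pm\int_\R\Hess H_1(\tau v)|_{B(v)}\,d\tau,\qquad v=\gamma'_{\sigma_i}(t_i),
\]
in a basis of $B(v)$ that does not depend on $H_1$. Taking for $H_1$ a quadratic form on $v^\perp$ times a cutoff function, we obtain every symmetric matrix. The image of our linear map is closed, so it contains each factor of $(\Sym_b)^m$.
\end{proof}

\begin{lemma}\label{generic}
There is $h\in C^\infty(M)$ for which $Z^h$ satisfies \eqref{star}.
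\end{lemma}

\begin{proof}
Let $D=\dim\mc Z+\dim\mc Q$, and choose $m$ with $\vartheta(m-b)>bD$. Surjectivity is an open condition. So Lemma \ref{onto} gives a finite-dimensional space $\mc F\subset C^\infty(M)$ and a finite cover of $\mc Z$ by compact sets $\mc Z'$ with the following property. Each $\mc Z'$ has its own points $\sigma_1,\dots,\sigma_m$, and for every $z\in\mc Z'$ the map $h\mapsto(Z^h_z(\sigma_i))_i$ sends $\mc F$ onto $(\Sym_b)^m$. The image of Lebesgue measure on the unit ball of $\mc F$ then has bounded support and bounded density, uniformly in $z\in\mc Z'$.

Let $Q\in\mc Q$ have norm one. By Lagrange interpolation in $\sigma$, we have $\norm{Q(\sigma_i,\cdot)}\ge C^{-1}$ for at least $m-b$ indices $i$. In a fixed ball, a polynomial of degree at most $b$ and norm at least $C^{-1}$ has modulus at most $a$ on a set of measure $O(a^{1/b})$, by the Remez inequality \cite{BrG}. Therefore, for fixed $(z,Q)$, the set of $h$ in the unit ball with
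\[
|Q(\sigma_i,Z_z^h(\sigma_i))|\le a\qquad(1\le i\le m)
\]
has measure $O(a^{(m-b)/b})$.

Take a net of mesh $\epsilon$, with $O(\epsilon^{-D})$ points, in the product of $\mc Z'$ and the unit sphere of $\mc Q$. If $Z^h$ violates \eqref{star} at a point of $\mc Z'$, the inequalities above hold at a point of the net with $a=C\epsilon^\vartheta$. The set of such $h$ thus has measure $O(\epsilon^{\vartheta(m-b)/b-D})$ for every $\epsilon$. It is therefore null.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rough}]
Take $h$ from Lemma \ref{generic}. Suppose that \eqref{star} fails for a sequence $\delta_j\to0$, with triples $z_j$ and polynomials $Q_j$. Normalize the polynomials $Q_j(\sigma,\delta_jY)$ and pass to a convergent subsequence. By \eqref{Zlimit}, $Z^h$ violates \eqref{star}, a contradiction. So \eqref{star} holds for small $\delta>0$, and Lemma \ref{blowup} applies.
\end{proof}

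\section{Growth of strong unstable curves}\label{s:growth}

We now fix $\bar g=e^{2\delta h}g$ as in Proposition \ref{rough}, with $\delta$ so small that $e^{2s\delta h}g\in\mc V$ for $0\le s\le1$. The symbols $\varphi^t$, $E^s$, $E^u$, $E^{0u}$, $E^{uu}$ refer to $\bar g$. Since $\bar g$ has countably many closed geodesics, we can fix $p\in V$ lying on none of them.

Let $n_p(T)$ be the largest number of visits to $p$ of a $\bar g$-geodesic segment of length $T$. For each $R$ there are finitely many geodesic loops at $p$ of length at most $R$. No geodesic runs through the same loop twice, since it would then be closed. Thus $n_p(T)\le T/R+C_R$ for every $R$, that is,
\begin{equation}\label{rare}
n_p(T)=o(T).
\end{equation}

\begin{definition}\label{admissible}
A sequence of partially hyperbolic geodesic flows $\psi_k^t$ is \textit{admissible} if their strong unstable bundles $E^{uu}_k$ have rank $d$, the estimates \eqref{rates} and \eqref{horizontal} hold with one constant, and there are $\rho_k\to0$ such that for every $N$, uniformly in $t\in[0,N]$:
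\begin{enumerate}
\item[(i)] $\psi_k^t\to\varphi^t$ uniformly on $X$.
\item[(ii)] $\norm{D^j\psi^t_k}\le C_N\rho_k^{1-j}$ for $1\le j\le r+1$.
\item[(iii)] The difference between the $(r+1)$-jets of $(t,x)\mapsto\psi_k^tx$ and $(t,x)\mapsto\varphi^tx$ tends to zero uniformly for $x\notin\Sigma_N(2\rho_k)$.
\end{enumerate}
\end{definition}

Let $\rho_k\to0$ and $\beta_k\in[0,1]$. By Lemma \ref{passage} and Proposition \ref{PH}, any metrics $g_k$ sufficiently $C^{r+2}$-close to $g_{\rho_k,\beta_k}$ give an admissible sequence. We fix an admissible sequence. Constants below do not depend on $k$.

\subsection{Tame pairs}

A nonvanishing function $v$ from a compact interval $I$ to a Euclidean space is \textit{tame} if $v^{(r-1)}$ is Lipschitz and
\[
|I|^j\,\norm{v^{(j)}}_\infty\le\min_I|v|\qquad(1\le j\le r).
\]
Then $\max|v|\le2\min|v|$. Tameness is preserved by restriction and by affine reparametrization. If the inequalities hold with an extra factor $C\ge1$ on the right, then cutting $I$ into $\lceil C\rceil$ equal parts makes $v$ tame on each part.

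\begin{lemma}\label{yomdin}
If $1\le|v|\le R$ and $|v^{(r)}|\le R$ on $[0,1]$, then $[0,1]$ can be cut into at most $CR^{1/r}\log(2R)$ intervals on which $v$ is tame. The constant depends only on $r$.
\end{lemma}

\begin{proof}
Cut $[0,1]$ into $\lceil(10R)^{1/r}\rceil$ equal intervals and rescale each to $[0,1]$. There $v=P+e$, where $P$ is a polynomial of degree less than $r$ and $|e^{(j)}|\le\frac1{10}$ for $0\le j\le r$. Unless $|P|$ is constant, cut again at the points where the polynomial $|P|^2$ equals a power of $4$. There are at most $C\log(2R)$ such points. On each resulting interval $I$ we have $\max|P|\le2\min|P|$. By Markov's inequality, $|I|^j|P^{(j)}|\le C\min_I|P|$ on $I$. Since $|e^{(j)}|\le\frac1{10}$ and $|v|\ge1$, the same holds for $v$ with a larger constant. A bounded number of further cuts of each interval finishes the proof.
\end{proof}

Embed $X$ in a Euclidean space, so that tangent vectors and multivectors lie in fixed Euclidean spaces. The \textit{length} $\ell(\gamma)$ of a pair $\gamma=(c,L)$ is the length of $c$. The pair is \textit{tame} if $\ell(\gamma)\le1$, the function $c'$ is tame, and the line $\bigwedge^{n-1}L(s)$ has a tame generator $\Xi(s)$. A tame pair parametrized by $[0,1]$ satisfies
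\begin{equation}\label{speed}
|c'|\ge\ell(\gamma)/2,\qquad|c^{(j)}|\le2\ell(\gamma)\quad(1\le j\le r+1).
\end{equation}

The next lemma says that strong unstable curves cross the lens transversally.

\begin{lemma}\label{cross}
There is $t_0>0$ such that, with $\Sigma(a):=\Sigma_{t_0}(a)$, the following holds. For every tame pair of $\psi_k$ and every $a>0$, the set $c^{-1}(\Sigma(a))$ is covered by at most $C$ intervals, each with image of length at most $Ca$.
\end{lemma}

\begin{proof}
For $\pi x$ near $p$, let $\Gamma(x)\in T_pM$ be the normal coordinate of the point closest to $p$ on the local $\bar g$-geodesic of $x$. The map $\Gamma$ is smooth, and $D\Gamma=d\pi$ on $\mc S$ at points over $p$. By \eqref{horizontal}, there is $t_0$ such that $|D\Gamma\xi|\ge C^{-1}|\xi|$ for all $\xi\in E_k^{uu}$ over $B(p,4t_0)$.

The case $a\ge t_0$ is trivial. If $a<t_0$, the points of $\Sigma(a)$ lie over $B(p,2t_0)$ and satisfy $|\Gamma|<a$. Over $B(p,4t_0)$, \eqref{speed} gives $|(\Gamma\circ c)'|\ge C^{-1}\ell(\gamma)$ and $|(\Gamma\circ c)''|\le C\ell(\gamma)$. Cut $[0,1]$ into a large fixed number of equal intervals. Each one whose image meets $\Sigma(a)$ stays over $B(p,4t_0)$, and on it
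\[
|\Gamma(c(s))-\Gamma(c(s'))|\ge C^{-1}\ell(\gamma)|s-s'|.
\]
The lemma follows.
\end{proof}

\begin{lemma}\label{complexity}
\begin{enumerate}
\item For $0\le t\le N$, every tame pair of $\psi_k$ can be cut into at most $C_N$ pieces with tame images under $\wh\psi_k^t$.
\item There are arbitrarily large $T$, each with a number $\ell_*\in(0,1)$, such that for large $k$ every tame pair of length at most $\ell_*$ can be cut into at most $e^{0.9T}$ pieces with tame images under $\wh\psi_k^T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The images of $c'$ and $\Xi$ are obtained by applying $D(s)=D\psi_k^t(c(s))$ and its $(n-1)$-th exterior power. We regard $D(s)$ as a matrix by composing it with the orthogonal projection onto $TX$.

(1) By iteration it suffices to treat $t\le t_0$. By Lemma \ref{cross}, we can cut the pair into boundedly many pieces, each of which either has length $O(\rho_k)$ or misses $\Sigma(2\rho_k)$. Rescale a piece to $[0,1]$. The derivatives of $D(s)$ up to order $r$ are bounded, by \eqref{speed} together with (ii) in the first case and (iii) in the second. The inverse of $D\psi_k^t$ is also bounded. So the images of $c'$ and $\Xi$ are tame up to a bounded factor, the image has bounded length, and boundedly many further cuts suffice.

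(2) Take first $t=N$ and a tame pair on $[0,1]$ that misses $\Sigma_N(2\rho_k)$. Suppose its length is at most a sufficiently small $\ell_N$. By (iii) and \eqref{speed}, the derivatives of orders $1,\dots,r$ of $D(s)$ and of its exterior power are then at most $1$. By \eqref{rates}, constant multiples of the images of $c'$ and $\Xi$ satisfy Lemma \ref{yomdin} with $R=Ce^{2.1(n-1)N}$, where $C$ does not depend on $N$. As $r=3n$, the common refinement of the two partitions has at most $CNe^{0.7N}$ intervals. Fix $N$ so that this is at most $e^{0.8N}$.

Now let $T=mN$, and proceed in $m$ steps of time $N$. If $\ell_*$ is small, all images up to time $T$ have length at most $\ell_N$. Call step $j$, for $0\le j<m$, \textit{exceptional} if $\psi_k^{jN}\circ c$ meets $\Sigma_N(2\rho_k)$. For small $\ell_*$ and large $k$ there are at most $2n_p(T)$ exceptional steps. Otherwise (i) would give, in the limit, a $\bar g$-geodesic that visits $p$ in more than $2n_p(T)$ of the intervals $[jN,(j+1)N]$.

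Use (1) at the exceptional steps and the bound $e^{0.8N}$ at the others. This produces at most $e^{0.8T}C_N^{2n_p(T)}$ pieces. By \eqref{rare}, this is at most $e^{0.9T}$ for all large $m$.
\end{proof}

\subsection{Regular measures}

For a pair $\gamma$ parametrized by $[0,1]$, let $m_\gamma$ be the image of Lebesgue measure in $\wh X$. Given a constant $C_*$, a probability measure $\nu$ on $\wh X$ is \textit{$k$-regular} if
\begin{equation}\label{regular}
\nu=\int m_\gamma\,d\mathbb P(\gamma),\qquad\int\frac{d\mathbb P(\gamma)}{\ell(\gamma)}\le C_*,
\end{equation}
for some probability $\mathbb P$ on the tame pairs of $\psi_k$.

We normalize generators by $|\Xi(0)|=1$ and give $(c,\Xi)$ the $C^{r-1}$ topology. By the Arzel\`a--Ascoli theorem, the tame pairs of length at least a given $\ell>0$ form a compact set for each $k$, and all these sets lie in one compact set. So the measures $\mathbb P$ in \eqref{regular} form a tight family, even as $k$ varies. In particular, the $k$-regular measures form a compact convex set.

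\begin{proposition}\label{growth}
The constant $C_*$ can be chosen so that the following holds for all large $k$. For every smooth pair $\gamma$ of $\psi_k$, the measure $(\wh\psi_k^t)_*m_\gamma$ is $k$-regular for all sufficiently large $t$.
\end{proposition}

\begin{proof}
Take $T$ and $\ell_*$ from Lemma \ref{complexity}. For $I\subset[0,1]$, let $\ell_j(I)$ be the length of $\psi_k^{jT}\circ c|_I$. We construct finite partitions of $[0,1]$ on whose intervals the image of $\gamma$ at time $jT$ is tame and has length at most $\ell_*$, and we estimate
\[
\mc M_j=\sum_I\frac{|I|}{\ell_j(I)} .
\]
For $j=0$, any fine partition will do. Given the $j$-th partition, cut each $I$ into at most $e^{0.9T}$ intervals $I'$ by Lemma \ref{complexity}(2). By \eqref{rates} and tameness,
\[
\frac{|I'|}{\ell_{j+1}(I')}\le Ce^{-0.95T}\frac{|I|}{\ell_j(I)},
\]
with $C$ independent of $T$. Then cut the images longer than $\ell_*$ into pieces with lengths in $[\ell_*/2,\ell_*]$. These pieces contribute at most $2/\ell_*$ to the sum. If $T$ was chosen large enough, we get
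\[
\mc M_{j+1}\le\tfrac12\mc M_j+2/\ell_* .
\]
Hence $\mc M_j\le5/\ell_*$ for large $j$. By Lemma \ref{complexity}(1) and the same computation, passing to a time in $[jT,(j+1)T]$ multiplies the sum by a bounded factor. Giving each piece the weight $|I|$ yields \eqref{regular}.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{s:proofB}

We keep the admissible sequence, and put $f=\varphi^{t_0}$ and $f_k=\psi_k^{t_0}$. Choose $\lambda>0$ and an adapted Riemannian metric on $X$ such that
\begin{equation}\label{adapted}
\norm{Df|E^s}<e^{-3\lambda},\qquad\norm{Df^{-1}|E^u}<1,\qquad\norm{Df^{-1}|E^{0u}}<e^\lambda .
\end{equation}
A measure on $\wh X$ is evaluated on subsets of $X$ through its projection.

\subsection{Nonzero Lyapunov exponents}

\begin{lemma}\label{limit}
Let $\nu_k$ be $k$-regular and $\wh\psi_k$-invariant. Then $\nu_k(\Sigma(a))\le Ca$ for all $a>0$. Every accumulation point $\nu$ of $(\nu_k)$ is carried by the graph of $E^u$, and gives zero mass to each weak stable leaf of $\varphi^t$.
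\end{lemma}

\begin{proof}
Lemma \ref{cross} gives $m_\gamma(\Sigma(a))\le Ca/\ell(\gamma)$ for tame pairs, which proves the first assertion. Since $\Sigma(a)$ is open, the same bound holds for $\nu$. So the compact set $\Sigma(0)=\bigcap_a\Sigma(a)$ is $\nu$-null. Outside it, $f_k\to f$ locally in $C^1$. Hence $\nu$ is invariant under $\wh\varphi^{t_0}$, and the geodesic of $\nu$-almost every point avoids $p$.

By tightness, $\nu=\int m_\gamma\,d\mathbb P$, where almost every $\gamma=(c,L)$ has positive length and is a $C^{r-1}$-limit of tame pairs $(c_k,L_k)$ of $\psi_k$, along a subsequence. In particular $c'\ne0$. For almost every $\gamma$ and almost every $s$, the geodesic of $c(s)$ avoids $p$. Then $D\psi_k^{-t}(c_k(s))\to D\varphi^{-t}(c(s))$ for each $t$. By \eqref{rates}, any limit $\xi$ of unit vectors of $E_k^{uu}(c_k(s))$ satisfies $|D\varphi^{-t}\xi|\le Ce^{-0.95t}$ for $t\ge0$, and so belongs to $E^{uu}$. Thus $E^{uu}_k(c_k(s))\to E^{uu}(c(s))$.

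It follows that $c'(s)\in E^{uu}\subset L(s)$ for almost every $s$, and by continuity for every $s$. So $\gamma$ is a pair for $\varphi^t$. By Proposition \ref{rough}, $L\cap E^s=0$ for $\nu$-almost every $(x,L)$. The forward orbit of such a point approaches the graph of $E^u$. By Poincar\'e recurrence, $\nu$ is carried by this graph.

Finally, $c$ is nowhere tangent to the weak stable foliation, so it meets each weak stable leaf at countably many parameters. This gives the last assertion.
\end{proof}

\begin{proposition}\label{NUH}
For large $k$ the flow $\psi_k^t$ is nonuniformly hyperbolic. Moreover, for each ergodic component $\mu$, the image $\wh\mu$ of $\mu$ under $x\mapsto(x,E^+(x))$ is $k$-regular.
\end{proposition}

\begin{proof}
Suppose that, for infinitely many $k$, the Oseledets regular points with fewer than $n-1$ positive exponents have positive volume. By Lemma \ref{curve} there is a smooth pair $\gamma_k$ lying almost everywhere over this set. Let $\nu_k$ be an accumulation point of the time averages of $(\wh\psi_k^t)_*m_{\gamma_k}$. It is invariant, and it is $k$-regular by Proposition \ref{growth}.

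Put $\Psi_k(x,L)=\log\min\{|Df_k\xi|:\xi\in L,\ |\xi|=1\}$. At almost every point of $\gamma_k$, the space $L$ contains a nonzero vector with nonpositive exponent, by a dimension count. So the time averages of $\Psi_k$ have nonpositive upper limit there, and Fatou's lemma gives $\int\Psi_k\,d\nu_k\le0$.

The functions $\Psi_k$ are uniformly bounded. Outside $\Sigma(0)$ they converge locally uniformly to the corresponding function for $f$, which is positive on the graph of $E^u$ by \eqref{adapted}. Lemma \ref{limit} then gives $\int\Psi_k\,d\nu_k>0$ for large $k$, a contradiction.

Now let $\mu$ be an ergodic component. Apply Lemma \ref{curve} to the set of Oseledets regular points $x$ such that $(x,E^+(x))$ is in the basin of $\wh\mu$. We get a curve $c$ in a leaf $W^{uu}(x)\subset W^+(x)$. The tangent spaces of $W^+(x)$ along $c$ define a smooth pair, almost all of whose points are in the basin of $\wh\mu$. The time averages of its measure converge to $\wh\mu$, which is therefore $k$-regular.
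\end{proof}

\subsection{Stable manifolds of uniform size}

The second derivatives of $f_k$ are unbounded as $k\to\infty$. The next lemma shows that typical orbits approach the lens too slowly for this to matter.

\begin{lemma}\label{discs}
For every small $\alpha>0$ there is $R_0>0$ with the following property. Let $\mu_k$ be an ergodic component of $\psi_k$ for each large $k$. Then, for large $k$, there is a set $Y_k$ with $\mu_k(Y_k)\ge\frac12$ such that each $x\in Y_k$ is the center of a disc $D_k^-(x)\subset W^-(x)$ satisfying:
\begin{enumerate}
\item In the exponential chart at $x$, it is a $C^1$ graph over the ball of radius $R_0$ in $E^-(x)$.
\item Its tangent spaces make an angle at most $\alpha$ with $E^s$.
\item $\dist(f_k^jx,f_k^jy)\le2R_0e^{-2\lambda j}$ for $y\in D_k^-(x)$ and $j\ge0$.
\end{enumerate}
The same holds for unstable discs $D_k^+(x)$, with time reversed.
\end{lemma}

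\begin{proof}
Let $E^{0+}$ be the sum of $E^+$ and the direction of the flow $\psi_k^t$. Call $x$ \textit{good} if $E^-(x)$ and $E^{0+}(x)$ are within angle $\alpha/2$ of $E^s(x)$ and $E^{0u}(x)$, and
\[
\norm{Df_k|E^-(x)}\le e^{-3\lambda},\qquad\norm{(Df_k|E^{0+}(x))^{-1}}\le e^\lambda .
\]
Apply Proposition \ref{NUH} and Lemma \ref{limit} to $\mu_k$ and to its image under the flip. Together with (iii) and \eqref{adapted}, they show that the $\mu_k$-measure of the good set tends to $1$.

Write $x_j=f_k^jx$, and fix a small $\epsilon>0$. Let $Y_k$ be the set of $x$ such that, for every $j\ge0$,
\begin{itemize}
\item at most $\epsilon j$ of the points $x_0,\dots,x_{j-1}$ are not good;
\item $x_j\notin\Sigma(a_j)$, where $a_j=a_0e^{-\lambda j/4}$.
\end{itemize}
By the maximal ergodic theorem, the first condition holds on a set of measure tending to $1$. The second fails on a set of measure at most $C\sum a_j$, which is less than $\frac14$ for a small fixed $a_0$. So $\mu_k(Y_k)\ge\frac12$ for large $k$.

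Let $x\in Y_k$, and let $\Pi^-$ and $\Pi^{0+}$ be the projections of the splitting $E^-\oplus E^{0+}$. The maps $Df_k^{\pm1}$ are uniformly bounded, and there is a good time within $\epsilon(j+1)$ before each time $j$. So if $\epsilon$ is small, then for $0\le i\le j$,
\begin{gather*}
\norm{Df_k^{j-i}|E^-(x_i)}\le e^{-3\lambda(j-i)+\lambda j/4},\qquad
\norm{Df_k^{i-j}|E^{0+}(x_j)}\le e^{\lambda(j-i)+\lambda j/4},\\
\norm{\Pi^-(x_j)}+\norm{\Pi^{0+}(x_j)}\le Ce^{\lambda j/4}.
\end{gather*}
Moreover $\norm{D^2f_k}\le C/a_j$ on the ball of radius $a_j/C$ about $x_j$. If $a_j\le4\rho_k$, this follows from (ii). Otherwise the ball misses $\Sigma(a_j/2)\supset\Sigma(2\rho_k)$, and it follows from (iii).

We now use the Lyapunov--Perron method. In exponential charts at $x_j$ and $x_{j+1}$, write $f_k(z)=Df_k\,z+R_j(z)$. Consider sequences $z_j\in T_{x_j}X$ with $\norm z:=\sup_je^{2\lambda j}|z_j|\le2R_0$. For $w\in E^-(x)$ with $|w|\le R_0$, define
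\[
(\mc L_wz)_j=Df_k^jw+\sum_{i<j}Df_k^{j-i-1}\Pi^-R_i(z_i)-\sum_{i\ge j}Df_k^{j-i-1}\Pi^{0+}R_i(z_i).
\]
If $R_0/a_0$ is small, the map $R_i$ has Lipschitz constant at most $CR_0a_0^{-1}e^{-7\lambda i/4}$ on the relevant ball. So the Lipschitz constant of $\mc L_w$ is at most
\[
\frac{CR_0}{a_0}\,\sup_j\Big(e^{-3\lambda j/4}\sum_{i<j}e^{-\lambda i/2}+e^{\lambda j}\sum_{i\ge j}e^{-9\lambda i/4}\Big)\le\frac{C'R_0}{a_0}.
\]
For small $R_0$, the operator $\mc L_w$ is thus a contraction of our ball of sequences. Its fixed point is an orbit of $f_k$ satisfying (3), with $\Pi^-z_0=w$. The map $w\mapsto z_0$ is $C^1$ and parametrizes a graph of slope $O(R_0/a_0)$. This gives (1), and also (2) after decreasing $R_0$. The unstable discs are obtained by the flip.
\end{proof}

\subsection{Ergodicity}

\begin{proposition}\label{ergodic}
For large $k$, the flow $\psi_k^t$ is nonuniformly hyperbolic and Bernoulli for the Liouville measure.
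\end{proposition}

\begin{proof}
By Proposition \ref{NUH} and Theorem \ref{pesin}, it suffices to show that there is only one ergodic component. Suppose that there are two, $\mu_k\ne\mu_k'$, for infinitely many $k$. We pass to subsequences freely. Apply Lemma \ref{discs} with $\alpha$ much smaller than the angle between $E^s$ and $E^{0u}$.

Choose $x_k$ with an unstable disc $D_k^+(x_k)$ almost all of whose points are in the basin of $\mu_k$. We may assume that $x_k\to x$ and that these graphs converge uniformly to a Lipschitz disc $D^+$. By (i) and Lemma \ref{discs}(3), $D^+$ lies in the local unstable manifold of $x$ for $\varphi^t$. It has the same dimension, so it is a neighborhood of $x$ there. In the same way, if $y_k\to y$ and $y_k$ lies in the set $Y_k$ associated with $\mu'_k$, then every limit of the discs $D_k^-(y_k)$ is a neighborhood of $y$, of uniform size, in its stable manifold for $\varphi^t$.

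The weak unstable leaf of $x$ is transverse to the fiber $\pi^{-1}(p)$, so only countably many of its orbits pass over $p$. Let $\nu'$ be a limit of the restrictions $\mu_k'|_{Y_k}$. It has mass at least $\frac12$, and it gives zero mass to each weak stable leaf by Lemma \ref{limit}. So we can choose $y$ in the support of $\nu'$, outside the weak stable leaves of those countably many orbits.

The flow $\varphi^t$ is a transitive Anosov flow. So there are a point $z$ in the interior of $D^+$ and a time $t>0$ such that $\varphi^tz$ is on the local stable manifold of $y$, as close to $y$ as we wish. By the choice of $y$, the orbit of $z$ does not pass over $p$. Hence the flows $\psi_k$ converge to $\varphi$ in $C^1$ near $(t,z)$.

Let $N_k$ be the set of points $\psi_k^\tau z'$, with $z'\in D_k^+(x_k)$ and $(\tau,z')$ in a small fixed neighborhood of $(t,z)$. This is an $n$-dimensional submanifold, and almost all of its points are in the basin of $\mu_k$. The $N_k$ converge uniformly to a neighborhood of $\varphi^tz$ in its weak unstable leaf. For large $k$ their tangent spaces are within angle $C\alpha$ of $E^{0u}$. Here $C$ is independent of $t$, because $E^u$ dominates its invariant complement.

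Near $\varphi^tz$, the manifolds $N_k$ and the discs $D_k^-(y')$, for $y'\in Y_k$ close to $y$, are therefore graphs of small slope over complementary subspaces. They are uniformly close to two manifolds that cross at $\varphi^tz$. So there is a neighborhood $U$ of $y$ such that, for large $k$, the manifold $N_k$ meets $D_k^-(y')$ transversally for every $y'\in Y_k\cap U$.

Since $y$ is in the support of $\nu'$, we have $\mu_k'(Y_k\cap U)>0$ for large $k$. By Theorem \ref{pesin}(3), a subset of $N_k$ of positive volume is in the basin of $\mu_k'$. This is impossible, because the basins of $\mu_k$ and $\mu'_k$ are disjoint.
\end{proof}

\subsection{End of the proof and consequences}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mc U$ be the interior, in the $C^{r+2}=C^{3n+2}$ topology, of the set of metrics with properties (1) and (2). We claim that $g_{\rho,\beta}\in\mc U$ for all small $\rho$ and all $\beta\in[0,1]$. Otherwise there are $\rho_k\to0$ and $\beta_k$ with $g_{\rho_k,\beta_k}\notin\mc U$. We can then choose metrics $g_k$ that fail (1) or (2) and are so close to $g_{\rho_k,\beta_k}$ that their flows form an admissible sequence. This contradicts Propositions \ref{PH} and \ref{ergodic}.

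The metrics $e^{2s\delta h}g$, $0\le s\le1$, belong to $\mc V$. Every metric in $\mc V$ has a partially hyperbolic flow, by Proposition \ref{PH} with $\beta=0$. It also has negative curvature, so it satisfies (2). Thus $\mc V\subset\mc U$.

The required path follows $e^{2s\delta h}g$ from $g$ to $\bar g$, and then $g_{\rho,\beta}$ from $\beta=0$ to $\beta=1$, for a small fixed $\rho$. Its endpoint has conjugate points by Lemma \ref{conjugate}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B1}]
The metrics in $\mc U$ with conjugate points form an open set containing $e^{2u_1}g$, and none of them is Anosov. The metric $g$ is real-analytic, and $u_1$ can be approximated in $C^{3n+2}$ by real-analytic functions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B2}]
The set of $s$ for which $e^{2u_s}g$ has an Anosov geodesic flow is open, contains $0$ and does not contain $1$. Let $s_*>0$ be the smallest parameter outside it. The metric $e^{2u_{s_*}}g$ belongs to $\mc U$ and is not Anosov. It is a $C^2$-limit of metrics without conjugate points, so it has no conjugate points.
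\end{proof}

\end{document}
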